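\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newcommand\RE{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\T{\mathcal{T}}
\newcommand\U{\mathcal{U}}
\newcommand\M{\mathcal{M}}
\newcommand\R{\mathcal{R}}
\newcommand\Ned{\mathcal{N}}
\newcommand\Sg{\boldsymbol{\Sigma}}
\newcommand\curl{\operatorname{\mathbf{curl}}}
\renewcommand\div{\operatorname{div}}
\newcommand\card{\operatorname{card}}
\newcommand\diam{\operatorname{diam}}
\newcommand\Span{\operatorname{span}}
\newcommand\tr{\operatorname{tr}}
\newcommand\uu{\boldsymbol{u}}
\newcommand\vv{\boldsymbol{v}}
\newcommand\ww{\boldsymbol{w}}
\newcommand\yy{\boldsymbol{y}}
\newcommand\zz{\boldsymbol{z}}
\newcommand\ee{\boldsymbol{e}}
\newcommand\pp{\boldsymbol{p}}
\newcommand\qq{\boldsymbol{q}}
\newcommand\rr{\boldsymbol{r}}
\newcommand\g{\boldsymbol{g}}
\newcommand\n{\boldsymbol{n}}
\newcommand\xxi{\boldsymbol{\xi}}
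\newcommand\heta{\widehat\eta}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\en}[1]{\|#1\|_a}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{property}{Property}

\begin{document}

\title[Instance optimal AFEM for Maxwell's eigenvalues]
{Instance optimality of the adaptive finite element method for the Maxwell
eigenvalue problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{65N30, 65N25, 35Q61, 65N50}
\keywords{edge finite elements, eigenvalue clusters, Maxwell's equations,
D\"orfler marking, instance optimality}

\begin{abstract}
We prove that the standard adaptive edge element scheme for the Maxwell
eigenvalue problem is instance optimal for every initial mesh and every bulk
parameter smaller than one. The result covers clusters of eigenvalues,
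piecewise constant anisotropic materials, and Lipschitz polyhedra of any
topology, and it implies convergence with optimal rates. The proof shows that
the error indicator concentrates near the elements that carry the local best
approximation error.
\end{abstract}
\maketitle

\section{Introduction}

This paper studies the adaptive approximation of Maxwell's eigenvalues by three
dimensional edge elements, with residual indicator and D\"orfler marking. We
show that the meshes generated by this scheme are as good as the best possible
ones, up to constant factors in the error and in the number of elements.

The indicator was analyzed in~\cite{BGRS1,BGRS2}. Boffi and Gastaldi~\cite{BG},
building on the theory for the mixed Laplacian~\cite{BGGG}, proved convergence
with optimal algebraic rates. Their theorem requires a sufficiently fine initial
mesh and a sufficiently small bulk parameter~$\theta$, and it is proved for a
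simple eigenvalue, a simply connected domain, and unit coefficients. Multilevel
solvers on adaptive meshes have recently been studied in~\cite{LXZ}.

The same two smallness conditions appear in the optimality theory for multiple
and clustered eigenvalues of elliptic operators~\cite{DHZ,gallistl,BD}. Each of
them has been addressed separately in other contexts. Starting from an arbitrary
mesh, Garau, Morin, and Zuppa~\cite{GMZ} proved convergence without rates for
elliptic eigenvalue problems, and Bespalov, Haberl, and Praetorius~\cite{BHP}
obtained optimal rates for compactly perturbed source problems. The restriction
on $\theta$ was removed only recently by Diening and Storn~\cite{DS}, who proved
optimal rates for the Poisson problem and all $\theta\in(0,1)$ by means of a new
property called estimator concentration.

Instance optimality is stronger than optimality of the rates: it compares each
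computed mesh with all meshes having a fixed fraction of its added elements, and
involves no approximation class. For loops without coarsening it is known in two
dimensions for a modified maximum marking strategy~\cite{DKS,IP}; optimal rates
for the unmodified maximum strategy are the subject of~\cite{Li}. We are not
aware of an instance optimality result for the standard loop with D\"orfler
marking, even for the Poisson problem.

Our main result, Theorem~\ref{th:main}, gives instance optimality for the scheme
of~\cite{BG} without either smallness condition. It holds for clusters, for
piecewise constant matrix coefficients, and for domains of any topology. Three
facts lead to it. First, the scheme drives the meshsize to zero by itself.
Second, if a set of elements carries almost all of the local best approximation
error, then a neighborhood of comparable cardinality carries almost all of the
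indicator. Third, this set can be chosen among the elements that are bisected
both in the competing mesh and within the next few adaptive steps, so that no
element is counted more than a fixed number of times. We need neither a mixed
formulation nor discrete reliability. When the computed eigenfunctions cover
only part of a multiple eigenvalue we obtain a weaker statement, with a
logarithmic loss (Theorem~\ref{th:split}).

Section~\ref{se:maxwell} introduces the problem and its discretization.
Section~\ref{se:adaptive} describes the scheme and states the main results,
together with the three properties on which they rest. All remaining proofs are
given in Section~\ref{se:proofs}.

\section{Maxwell's eigenvalue problem and its edge element discretization}
\label{se:maxwell}

Let $\Omega\subset\RE^3$ be a bounded connected Lipschitz polyhedron and $\T_0$
a conforming tetrahedral mesh of $\Omega$. The coefficients $\varepsilon$ and
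$\mu$ are real symmetric positive definite matrices, constant on each element of
$\T_0$. On $V=\mathbf{H}_0(\curl;\Omega)$ we consider the forms
\[
b(\uu,\vv)=(\varepsilon\uu,\vv),\qquad
c(\uu,\vv)=(\mu^{-1}\curl\uu,\curl\vv),\qquad a=b+c.
\]
The norms $\|\cdot\|_b$ and $\en{\cdot}$ are equivalent to the $L^2$ norm
$\|\cdot\|_0$ and to the graph norm $\|\cdot\|_{\curl}$, respectively. The
eigenvalue problem reads: find $\lambda=\omega^2>0$ and $\uu\in V$, $\uu\ne0$,
such that
\begin{equation}
c(\uu,\vv)=\lambda\,b(\uu,\vv)\quad\forall\vv\in V.
\label{eq:var}
\end{equation}
Let $Z$ be the kernel of $\curl$ in $V$, which includes the harmonic fields. Let
$X$ be its $b$-orthogonal complement in $V$, and $Q:V\to X$ the projection along
$Z$. The space $X$ is compactly embedded in $L^2(\Omega)^3$
(see~\cite{hiptmair}). Hence~\eqref{eq:var} has eigenvalues
$0<\lambda_1\le\lambda_2\le\dots$ tending to infinity, with $b$-orthonormal
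eigenfunctions $\uu_j\in X$. In particular, $\div(\varepsilon\uu_j)=0$.

As in~\cite{BG}, meshes are refined by bisection according to~\cite{stevenson},
and $\T_0$ is labeled as required there. This is a combinatorial condition,
unrelated to the meshsize. We denote by $\TT$ the set of conforming refinements
of $\T_0$ and put
\[
N(\T)=\card\T-\card\T_0,\qquad h_K=|K|^{1/3},\qquad h_\T=\max_{K\in\T}h_K.
\]
Thus $N(\T)$ is the number of tetrahedra that are bisected in the construction
of $\T$. We use three facts from~\cite{stevenson} (see also~\cite{BDD}). The
family $\TT$ is uniformly shape regular. The descendants of generation $3n$ of
the initial elements form a mesh $\U_n\in\TT$. Finally, if $\T_{k+1}$ is the
smallest conforming refinement of $\T_k$ in which the elements of
$\M_k\subset\T_k$ are bisected, then
\begin{equation}
N(\T_\ell)\le C\sum_{k<\ell}\card\M_k.
\label{eq:closure}
\end{equation}

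Let $\Ned$ be the local N\'ed\'elec space of the first or second family, of any
fixed degree, and set
\[
\Sg_\T=\{\vv\in V:\vv|_K\in\Ned\ \forall K\in\T\},\qquad Z_\T=Z\cap\Sg_\T.
\]
Let $X_\T$ be the $b$-orthogonal complement of $Z_\T$ in $\Sg_\T$. The discrete
problem is: find $\lambda_\T>0$ and $\uu_\T\in\Sg_\T$, $\uu_\T\ne0$, such that
\begin{equation}
c(\uu_\T,\vv)=\lambda_\T\,b(\uu_\T,\vv)\quad\forall\vv\in\Sg_\T.
\label{eq:varh}
\end{equation}
Its eigenvalues are $0<\lambda_{\T,1}\le\lambda_{\T,2}\le\dots$, and the
eigenfunctions $\uu_{\T,j}$ are chosen to form a $b$-orthonormal basis of
$X_\T$.

We fix a finite nonempty set $J$ of indices with $\max J\le\dim X_{\T_0}$. We
call $J$ a \emph{cluster} if it does not split a multiple eigenvalue, that is,
if $\lambda_i\ne\lambda_j$ whenever $j\in J$ and $i\notin J$. In all cases $W$
denotes the sum of the eigenspaces of the $\lambda_j$, $j\in J$.

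\begin{remark}
The condition $\max J\le\dim X_{\T_0}$ only says that the discrete eigenvalues
to be computed exist. It is inherited by all refinements, since
$\dim X_\T=\dim\curl\Sg_\T$.
\end{remark}

\section{Error indicator and adaptive scheme}
\label{se:adaptive}

We use the indicator of~\cite{BGRS2,BG}, summed over $J$:
\[
\begin{split}
\eta_\T(K)^2=\sum_{j\in J}\bigg[&(\diam K)^2\Big(
\big\|\varepsilon\uu_{\T,j}
-\lambda_{\T,j}^{-1}\curl(\mu^{-1}\curl\uu_{\T,j})\big\|_{0,K}^2
+\|\div(\varepsilon\uu_{\T,j})\|_{0,K}^2\Big)\\
&+\frac12\sum_F\diam F\Big(
\big\|\lambda_{\T,j}^{-1}\jump{\mu^{-1}\curl\uu_{\T,j}\times\n}\big\|_{0,F}^2
+\|\jump{\varepsilon\uu_{\T,j}\cdot\n}\|_{0,F}^2\Big)\bigg].
\end{split}
\]
Here $F$ runs over the inner faces of $K$ and $\jump{\cdot}$ is the jump across
$F$. For $\M\subset\T$ we write $\eta_\T(\M)^2=\sum_{K\in\M}\eta_\T(K)^2$, and
we omit the argument $\M$ when $\M=\T$. The same conventions apply to all
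elementwise quantities below. A subscript $\ell$ stands for $\T_\ell$.

Let $\theta\in(0,1)$. At level $\ell$ the scheme solves~\eqref{eq:varh} on
$\T_\ell$ and, following~\cite{dorfler}, selects a set $\M_\ell\subset\T_\ell$
of minimal cardinality with
\begin{equation}
\theta\eta_\ell^2\le\eta_\ell(\M_\ell)^2.
\label{eq:dorfler}
\end{equation}
Then $\T_{\ell+1}$ is the smallest conforming refinement in which the elements
of $\M_\ell$ are bisected. If the discrete eigenfunctions or the set $\M_\ell$
are not unique, any choice is allowed. We set
$W_\ell=\Span\{\uu_{\ell,j}:j\in J\}$ and measure errors by the gap
\[
\delta(W,Y)=\sup_{\substack{\uu\in W\\ \|\uu\|_{\curl}=1}}\,
\inf_{\vv\in Y}\|\uu-\vv\|_{\curl}.
\]

Constants may depend on $\Omega$, $\varepsilon$, $\mu$, $\T_0$, $\Ned$, $J$, and
$\theta$. They do not depend on the refined meshes or on the choices made by the
scheme. We write $\lesssim$ and $\simeq$ for inequalities and equivalences up to
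such constants. The symbol $\rho$ denotes a nondecreasing function with the same
dependencies, possibly different at each occurrence, such that $\rho(h)\to0$ as
$h\to0$.

\begin{thm}
\label{th:main}
Let $J$ be a cluster. For every initial mesh $\T_0$ and every $\theta\in(0,1)$
there is a constant $C$ such that, for all $\ell\ge0$,
\begin{equation}
\delta(W,W_\ell)\le
C\min\big\{\delta(W,\Sg_\T):\T\in\TT,\ N(\T)\le N(\T_\ell)/C\big\}.
\label{eq:instance}
\end{equation}
Moreover, there is $q\in(0,1)$ such that, for all $\ell,m\ge0$,
\begin{equation}
\delta(W,W_{\ell+m})\le Cq^m\delta(W,W_\ell),\qquad
\max_{j\in J}|\lambda_j-\lambda_{\ell,j}|\le C\delta(W,W_\ell)^2.
\label{eq:linear}
\end{equation}
\end{thm}

The approximation classes used in~\cite{BG} are defined by the seminorm
\[
|W|_{\mathcal{A}_s}=\sup_{m\ge1}m^s
\min\{\delta(W,\Sg_\T):\T\in\TT,\ N(\T)<m\}.
\]
Taking $m=\lfloor N(\T_\ell)/C\rfloor+1$ and using~\eqref{eq:instance}, we obtain
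the estimate of~\cite{BG} without its smallness assumptions.

\begin{corollary}
Under the hypotheses of Theorem~\ref{th:main}, for all $s>0$ and $\ell\ge1$,
\[
\delta(W,W_\ell)\le
C^{1+s}(\card\T_\ell-\card\T_0)^{-s}|W|_{\mathcal{A}_s}.
\]
\end{corollary}

Multiplicities are usually unknown in advance, so we also consider sets $J$ that
need not be clusters.

\begin{thm}
\label{th:split}
Let $J$, $\T_0$, and $\theta\in(0,1)$ be arbitrary. Then $\eta_\ell\to0$. For
$j\in J$, the distance in $V$ from $\uu_{\ell,j}$ to the eigenspace of
$\lambda_j$ is at most $C\eta_\ell$, and
$|\lambda_j-\lambda_{\ell,j}|\le C\eta_\ell^2$. Moreover, for $\ell\ge1$, the
quantity $\eta^*_\ell=\min_{k\le\ell}\eta_k$ satisfies, with some $q\in(0,1)$,
\begin{equation}
\eta^*_\ell\le Cq^\ell,\qquad
\eta^*_\ell\le
C\min\big\{\delta(W,\Sg_\T):N(\T)\le N(\T_\ell)/(C\ell)\big\}.
\label{eq:split}
\end{equation}
In particular, if $|W|_{\mathcal{A}_s}<\infty$, then
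$\eta^*_\ell=O\big((N(\T_\ell)/\log N(\T_\ell))^{-s}\big)$.
\end{thm}

We now introduce the quantities used in the analysis. Let $P_\T$ be the
$a$-orthogonal projection onto $\Sg_\T$. The global and local best approximation
errors of $\vv\in V$ are
\[
E_\T(\vv)=\en{\vv-P_\T\vv},\qquad
\beta_\T(K;\vv)=\min_{\pp\in\Ned}\|\vv-\pp\|_{\curl,K}.
\]
For $\g\in L^2(\Omega)^3$ and piecewise polynomial $\vv$ we define
\[
\begin{split}
I_\T(K;\g,\vv)^2={}&
h_K^2\|\varepsilon\g-\curl(\mu^{-1}\curl\vv)\|_{0,K}^2
+h_K^2\|\div(\varepsilon\vv)\|_{0,K}^2\\
&+h_K\|\jump{\mu^{-1}\curl\vv\times\n}\|_{0,\partial K\cap\Omega}^2
+h_K\|\jump{\varepsilon\vv\cdot\n}\|_{0,\partial K\cap\Omega}^2.
\end{split}
\]
For each $\M\subset\T$, $I_\T(\M;\g,\vv)$ is a seminorm of the pair $(\g,\vv)$.
For an eigenpair $(\lambda,\uu)$ of~\eqref{eq:var} with $\uu\in W$, and for
$j\in J$, we set
\[
\zeta_\T(K;\uu)=I_\T\big(K;(\lambda+1)\uu-P_\T\uu,P_\T\uu\big),\qquad
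\heta_{\T,j}(K)=I_\T(K;\lambda_{\T,j}\uu_{\T,j},\uu_{\T,j}).
\]
The first quantity is the residual indicator of the source problem
$a(\uu,\cdot)=(\lambda+1)b(\uu,\cdot)$. The second is equivalent to the $j$-th
contribution to $\eta_\T(K)$, see~\eqref{eq:equiv}.

Both theorems follow from the next three properties, none of which requires $J$
to be a cluster.

\begin{property}[Decay of the meshsize]
\label{p:mesh}
For every $H>0$ there is $\ell_0$, independent of the choices made by the
scheme, such that $h_\ell\le H$ for all $\ell\ge\ell_0$.
\end{property}

\begin{property}[Comparison with the source problem]
\label{p:source}
If $h_\T$ is small enough, there are eigenfunctions $\xxi_j$ of~\eqref{eq:var}
associated with $\lambda_j$ $(j\in J)$, depending on $\T$, such that
$|b(\xxi_i,\xxi_j)-\delta_{ij}|\le\rho(h_\T)$ and
\begin{gather}
\en{\xxi_j-\uu_{\T,j}}\lesssim E_\T(\xxi_j),\qquad
|\lambda_j-\lambda_{\T,j}|\lesssim E_\T(\xxi_j)^2,
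\label{eq:apriori}\\
|\heta_{\T,j}(\M)-\zeta_\T(\M;\xxi_j)|\le\rho(h_\T)E_\T(\xxi_j)
\quad\forall\M\subset\T.
\label{eq:compare}
\end{gather}
\end{property}

\begin{property}[Concentration]
\label{p:conc}
There is $t_0$ with the following property. For every integer $t\ge t_0$, every
$\T\in\TT$, and every $\R\subset\T$, there is a set $\R^t\subset\T$ with
$\card\R^t\lesssim t^{12t}\card\R$ such that all eigenfunctions $\uu\in W$
satisfy
\[
\zeta_\T(\T\setminus\R^t;\uu)^2\lesssim
(t^{-1/2}+h_\T)E_\T(\uu)^2+E_\T(\uu)\,\beta_\T(\T\setminus\R;\uu).
\]
The hidden constants do not depend on $t$.
\end{property}

\begin{remark}
Property~\ref{p:conc} is a counterpart of the estimator concentration
of~\cite{DS}, and the idea of reaching all $\theta<1$ by enlarging the
comparison set is found there. The proof in~\cite{DS} rests on the fractional
Sobolev stability of the Ritz projection for Lagrange elements, whereas ours
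uses a multilevel splitting of the error. For instance optimality it matters
that $\card\R^t$ is controlled by $\card\R$ alone, however many bisections are
needed to reduce the error on $\R$.
\end{remark}

\section{Proof of the main results}
\label{se:proofs}

We first collect the known results that we need. Let $\boldsymbol{F}_\T$ be the
space of face elements with vanishing normal trace that follows $\Sg_\T$ in the
discrete de Rham complex. Let $L_n\subset H^1_0(\Omega)$ be the space of
continuous piecewise affine functions on $\U_n$.

\begin{proposition}
\label{pr:known}
The following statements hold.
\begin{enumerate}
\item[(i)] There are projections $\Pi_\T$ and $\Pi^d_\T$ from $L^2(\Omega)^3$
onto $\Sg_\T$ and $\boldsymbol{F}_\T$, bounded in $L^2$ uniformly in $\T\in\TT$,
such that $\curl\Pi_\T\vv=\Pi^d_\T\curl\vv$ for $\vv\in V$.
\item[(ii)] Every $\vv\in V$ can be written as $\vv=\nabla\varphi+\zz$ with
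$\varphi\in H^1_0(\Omega)$, $\zz\in H^1_0(\Omega)^3$, and
$\|\varphi\|_1+\|\zz\|_1\lesssim\en{\vv}$.
\item[(iii)] Every $\varphi\in H^1_0(\Omega)$ is the sum of a series
$\sum_{n\ge0}\varphi_n$ with $\varphi_n\in L_n$ and
$\sum_n4^n\|\varphi_n\|_0^2\lesssim\|\varphi\|_1^2$. Conversely,
$\|\sum_n\varphi_n\|_1^2\lesssim\sum_n4^n\|\varphi_n\|_0^2$ for arbitrary
$\varphi_n\in L_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
See~\cite{CW,EG16} for (i), \cite{HP} for (ii), and~\cite{oswald,BY} for (iii).
\end{proof}

In the next statement, polynomials have degree at most that of $\Ned$, and
$\widetilde K$ is the union of $K$ and the elements sharing a face with it.

\begin{proposition}
\label{pr:res}
Let $\T\in\TT$ and $\g\in L^2(\Omega)^3$.
\begin{enumerate}
\item[(i)] If $\vv\in V$ is piecewise polynomial on $\T$, then
$I_\T(\g,\vv)\lesssim h_\T\|\g\|_0+\en{\vv}$.
\item[(ii)] If $\vv\in\Sg_\T$ and $\T'$ refines $\T$, then, with
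$c_0=1-2^{-1/3}$,
\[
I_{\T'}(\g,\vv)^2\le I_\T(\g,\vv)^2-c_0I_\T(\T\setminus\T';\g,\vv)^2.
\]
\item[(iii)] Let $\vv\in\Sg_\T$ and $\tau\in\RE$. If
$b(\g,\cdot)-c(\vv,\cdot)$ vanishes on $\Sg_\T$ and
$\div(\varepsilon(\g-\tau\vv))=0$ in $\Omega$, then
\[
|b(\g,\ww)-c(\vv,\ww)|\lesssim(1+|\tau|)I_\T(\g,\vv)\en{\ww}
\quad\forall\ww\in V.
\]
\item[(iv)] Let $(\lambda,\uu)$ solve~\eqref{eq:var}. If $\g$ and $\vv\in V$ are
polynomial on each element of $\widetilde K$, then
$I_\T(K;\g,\vv)\lesssim\|\uu-\vv\|_{\curl,\widetilde K}
+h_K\|\lambda\uu-\g\|_{0,\widetilde K}$.
\end{enumerate}
\end{proposition}

\begin{proof}
These are the standard residual estimates, see~\cite{beck,schoberl,CKNS}.
Inverse and trace inequalities give (i). For (ii), a bisection multiplies $h_K$
by $2^{-1/3}$ and creates no new jumps. For (iii), write
$\ww=\nabla\varphi+\zz$ and let $\varphi_\T$, $\zz_\T$ be the piecewise affine
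Scott--Zhang interpolants. Subtract from $\ww$ the field $\nabla\varphi_\T$ and
the lowest order edge interpolant of $\zz_\T$, use
$b(\g,\nabla\,\cdot\,)=\tau b(\vv,\nabla\,\cdot\,)$, and integrate by parts on
each element. Finally, (iv) follows by testing
$\curl(\mu^{-1}\curl\uu)=\lambda\varepsilon\uu$ and $\div(\varepsilon\uu)=0$
with element and face bubbles. No oscillation appears because the residuals are
polynomials.
\end{proof}

For an eigenfunction $\uu\in W$, apply (iii) with $\vv=P_\T\uu$,
$\g=(\lambda+1)\uu-\vv$, and $\tau=-1$; the functional is then
$a(\uu-\vv,\cdot)$. Since $\g=\lambda\vv+(\lambda+1)(\uu-\vv)$, the converse
bound follows from (iv) applied to the pair $(\lambda\vv,\vv)$. Thus
\begin{equation}
\zeta_\T(\uu)\simeq E_\T(\uu)\qquad\forall\T\in\TT.
\label{eq:releff}
\end{equation}

Smooth compactly supported fields are dense in $V$ and in $L^2(\Omega)^3$.
Therefore, on a precompact subset of either space, the distance to $\Sg_\T$ in
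the corresponding norm tends to zero uniformly as $h_\T\to0$. The next lemma is
classical (see~\cite{hiptmair,acta}). We include the proof because part of it is
needed on coarse meshes.

\begin{lemma}
\label{le:kernel}
For all $\T\in\TT$ and $\vv\in X_\T$,
\begin{equation}
\|\vv\|_0\lesssim\|Q\vv\|_0\lesssim\|\curl\vv\|_0,\qquad
\|\vv-Q\vv\|_0\le\rho(h_\T)\|\curl\vv\|_0.
\label{eq:Q}
\end{equation}
Moreover, $\lambda_{\T,j}\simeq1$ for $j\in J$, and for every fixed $i$ we have
$\lambda_{\T,i}\to\lambda_i$ as $h_\T\to0$.
\end{lemma}

\begin{proof}
Let $\ww=Q\vv$. The commuting property gives $\vv-\Pi_\T\ww\in Z_\T$, so this
field is $b$-orthogonal to $\vv$ and to $\ww$. Hence
\[
\|\vv-\ww\|_b\le\|\Pi_\T\ww-\ww\|_b\lesssim
\min_{\yy\in\Sg_\T}\|\ww-\yy\|_0\le\|\ww\|_0.
\]
Since $X$ is compactly embedded in $L^2(\Omega)^3$ and
$\|\ww\|_0\lesssim\|\curl\ww\|_0$ on $X$, this proves~\eqref{eq:Q}. In
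particular, $\lambda_{\T,1}\gtrsim1$.

For $\vv\in X_{\T_0}$, let $\vv'$ be its $b$-orthogonal projection onto $X_\T$.
Then $\curl\vv'=\curl\vv$ and $Q\vv'=Q\vv$. Equivalence of norms on $X_{\T_0}$
gives $\|\vv'\|_b\ge\|Q\vv\|_b\gtrsim\|\curl\vv'\|_0$. The map $\vv\mapsto\vv'$
is injective, so the min-max principle yields $\lambda_{\T,j}\lesssim1$ for
$j\le\dim X_{\T_0}$.

For $\vv\in X_\T$ we have $\|\vv\|_b^2\le\|Q\vv\|_b^2+\rho(h_\T)c(\vv,\vv)$ and
$c(Q\vv,Q\vv)=c(\vv,\vv)$. Hence
$\lambda_{\T,i}^{-1}\le\lambda_i^{-1}+\rho(h_\T)$. On the other hand
$a(\cdot,\zz)=b(\cdot,\zz)$ for $\zz\in Z_\T$, so that
\begin{equation}
P_\T\uu\in X_\T\quad\text{whenever $\uu\in V$ is $b$-orthogonal to $Z_\T$}.
\label{eq:PX}
\end{equation}
The trial space $P_\T\Span\{\uu_1,\dots,\uu_i\}$ then shows that
$\limsup\lambda_{\T,i}\le\lambda_i$.
\end{proof}

By Lemma~\ref{le:kernel} and shape regularity,
\begin{equation}
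\eta_\T(K)^2\simeq\heta_\T(K)^2:=\sum_{j\in J}\heta_{\T,j}(K)^2
\qquad\forall K\in\T,\ \forall\T\in\TT,
\label{eq:equiv}
\end{equation}
and Proposition~\ref{pr:res}(i) gives $\eta_\T\lesssim1$.

The last preliminary result is the equivalence of global and local best
approximation, due to Veeser~\cite{veeser} in $H^1$ and to Chaumont-Frelet and
Vohral\'{\i}k~\cite{CFV} in $\mathbf{H}(\curl)$. Here is a short proof of the
version we use.

\begin{lemma}
\label{le:local}
For all $\T\in\TT$ and $\vv\in V$ we have $E_\T(\vv)\lesssim\beta_\T(\vv)$.
\end{lemma}

\begin{proof}
Let $\yy$ be the elementwise best approximation of $\vv$ and $\qq$ its
elementwise curl. On boundary faces, let the jump be the trace. The tangential
jumps of $\vv$ and the normal jumps of $\curl\vv$ vanish on all faces, and
$\curl\vv-\qq$ is divergence free on each element. Green's formulas tested with
face bubbles give
\[
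\sum_F\diam F\big(\|\jump{\yy\times\n}\|_{0,F}^2
+\|\jump{\qq\cdot\n}\|_{0,F}^2\big)
\lesssim\|\vv-\yy\|_0^2+\|\curl\vv-\qq\|_0^2=\beta_\T(\vv)^2.
\]
Average the degrees of freedom of $\yy$ and $\qq$ and set those on
$\partial\Omega$ to zero. This produces $\yy_\T\in\Sg_\T$ and
$\qq_\T\in\boldsymbol{F}_\T$ such that $\|\yy-\yy_\T\|_0^2+\|\qq-\qq_\T\|_0^2$
is bounded by a constant times the left hand side (see~\cite{EG17}). By
Proposition~\ref{pr:known}(i),
\[
\|\vv-\Pi_\T\vv\|_0+\|\curl\vv-\Pi^d_\T\curl\vv\|_0
\lesssim\|\vv-\yy_\T\|_0+\|\curl\vv-\qq_\T\|_0\lesssim\beta_\T(\vv),
\]
and the left hand side controls $\en{\vv-\Pi_\T\vv}$.
\end{proof}

\subsection{Proof of Property~\ref{p:mesh}}

We adapt an idea of~\cite{GMZ}: an element that is never refined would force an
eigenfunction to be a polynomial there.

\begin{lemma}
\label{le:ucp}
No eigenfunction of~\eqref{eq:var} is a polynomial on a nonempty open set.
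\end{lemma}

\begin{proof}
Suppose that $\uu$ is a polynomial on a ball contained in some $K\in\T_0$. The
identity $\lambda\varepsilon\uu=\curl(\mu^{-1}\curl\uu)$ and a comparison of
degrees give $\uu=0$ on that ball.

On any open set where this identity holds with constant coefficients, $\uu$
solves
\[
\curl(\mu^{-1}\curl\uu)-\varepsilon\nabla\div(\varepsilon\uu)
-\lambda\varepsilon\uu=0.
\]
The quadratic form of the principal symbol at $\pp\ne0$ is
$\vv\mapsto\mu^{-1}(\pp\times\vv)\cdot(\pp\times\vv)
+(\pp\cdot\varepsilon\vv)^2$, which is positive definite. The system is elliptic
with constant coefficients, so $\uu$ is analytic on such a set. Hence $\uu=0$ on
$K$.

Let $K'\in\T_0$ share a face with $K$. Since $\uu$ vanishes on $K$, it satisfies
the weak equation in the interior of $K\cup K'$ with the constant coefficients
of $K'$. It is therefore analytic there, and vanishes on $K'$. As $\Omega$ is
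connected, repeating the argument gives $\uu=0$, a contradiction.
\end{proof}

Consider any sequence generated by the scheme, and let $V_\infty$ be the closure
of $\bigcup_\ell\Sg_\ell$ in $V$. By Lemma~\ref{le:kernel} there is a
subsequence along which, for all $j\in J$,
$\lambda_{\ell,j}\to\lambda_j^\infty>0$ and
$\uu_{\ell,j}\rightharpoonup\uu_j^\infty\in V_\infty$ weakly in $V$.

We claim that the convergence is strong. The limit $\uu_j^\infty$ is
$b$-orthogonal to every $Z_k$, because these spaces are nested. Hence
$\vv_\ell=\uu_{\ell,j}-P_\ell\uu_j^\infty$ belongs to $X_\ell$ by~\eqref{eq:PX}.
Since $P_\ell\uu_j^\infty\to\uu_j^\infty$ in $V$, we have
$\vv_\ell\rightharpoonup0$ in $V$. The compact embedding of $X$
and~\eqref{eq:Q} give $\|\vv_\ell\|_0\lesssim\|Q\vv_\ell\|_0\to0$. Thus
$\|\uu_j^\infty\|_b=1$. Passing to the limit in~\eqref{eq:varh} gives
$c(\uu_j^\infty,\cdot)=\lambda_j^\infty b(\uu_j^\infty,\cdot)$ on $V_\infty$.
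Therefore $\en{\uu_j^\infty}^2=1+\lambda_j^\infty=\lim\en{\uu_{\ell,j}}^2$,
which proves the claim.

By~\eqref{eq:dorfler} and~\eqref{eq:equiv},
$\heta_\ell(\M_\ell)\gtrsim\heta_\ell$. If $\ell<\ell'$ are consecutive indices
of the subsequence, then $\M_\ell\subset\T_\ell\setminus\T_{\ell'}$.
Proposition~\ref{pr:res}(i) and (ii) give a fixed $q_0<1$ such that
\[
\heta_{\ell'}\le q_0\heta_\ell+C\sum_{j\in J}
\big(\en{\uu_{\ell',j}-\uu_{\ell,j}}+|\lambda_{\ell',j}-\lambda_{\ell,j}|\big).
\]
The sum tends to zero, so $\heta_\ell\to0$ along the subsequence.
Proposition~\ref{pr:res}(iii) with $\tau=\lambda_{\ell,j}$ now shows that
$(\lambda_j^\infty,\uu_j^\infty)$ solves~\eqref{eq:var} for all test functions
in $V$.

Only finitely many tetrahedra of size larger than a given $H$ can be produced by
bisection. If $h_\ell>H$ for all $\ell$, one of them belongs to all $\T_\ell$
from some level on. Then $\uu_j^\infty$ is a polynomial on it, contrary to
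Lemma~\ref{le:ucp}.

It remains to see that $\ell_0$ is independent of the choices. The finite
sequences $(\T_0,\dots,\T_\ell)$ with $h_\ell>H$ that the scheme can generate
form a finitely branching tree. We have shown that it has no infinite branch, so
it is finite by K\"onig's lemma.\qed

\subsection{Proof of Property~\ref{p:source}}

We use the projection onto the discrete eigenspace as in~\cite{gallistl,BD}. The
kernel of $\curl$ is handled by~\eqref{eq:Q}.

Let $\lambda$ be one of the $\lambda_j$, $j\in J$, let $\mathcal{E}$ be its
eigenspace, and set $J_\lambda=\{i:\lambda_i=\lambda\}$. For small $h_\T$,
Lemma~\ref{le:kernel} applied to the indices adjacent to $J_\lambda$ gives
\begin{equation}
|\lambda_{\T,i}-\lambda|\gtrsim1+\lambda_{\T,i}\qquad\forall i\notin J_\lambda.
\label{eq:gap}
\end{equation}
Let $\uu\in\mathcal{E}$ and $\ee=\uu-P_\T\uu$. By~\eqref{eq:PX} we can write
$P_\T\uu=\sum_i\alpha_i\uu_{\T,i}$. We define
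$\Lambda\uu=\sum_{i\in J_\lambda}\alpha_i\uu_{\T,i}$ and claim that
\begin{equation}
\en{P_\T\uu-\Lambda\uu}\le\rho(h_\T)E_\T(\uu).
\label{eq:super}
\end{equation}

Let $A:L^2(\Omega)^3\to V$ be defined by $a(A\g,\cdot)=b(\g,\cdot)$. It maps the
unit ball of $X$ to a precompact subset of $V$. For $\vv\in X_\T$, Galerkin
orthogonality and~\eqref{eq:Q} give
\begin{equation}
b(\ee,\vv)=b(\ee,\vv-Q\vv)+a(\ee,AQ\vv-P_\T AQ\vv)
\le\rho(h_\T)\en{\ee}\en{\vv}.
\label{eq:dual}
\end{equation}
Next, $(1+\lambda_{\T,i})\alpha_i=a(\uu,\uu_{\T,i})=(1+\lambda)b(\uu,\uu_{\T,i})$,
which means
\[
(\lambda_{\T,i}-\lambda)\alpha_i=(1+\lambda)b(\ee,\uu_{\T,i}).
\]
The field
$\rr=\sum_{i\notin J_\lambda}\operatorname{sign}(\lambda_{\T,i}-\lambda)
\alpha_i\uu_{\T,i}\in X_\T$ has the same $a$-norm as $P_\T\uu-\Lambda\uu$.
By~\eqref{eq:gap},
\[
\en{\rr}^2=\sum_{i\notin J_\lambda}(1+\lambda_{\T,i})\alpha_i^2
\lesssim\sum_{i\notin J_\lambda}|\lambda_{\T,i}-\lambda|\alpha_i^2
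=(1+\lambda)b(\ee,\rr),
\]
and~\eqref{eq:super} follows from~\eqref{eq:dual}.

Consequently $\en{\uu-\Lambda\uu}\lesssim E_\T(\uu)\le\rho(h_\T)\|\uu\|_b$. For
small $h_\T$, the map $\Lambda$ is thus a bijection from $\mathcal{E}$ onto
$\Span\{\uu_{\T,i}:i\in J_\lambda\}$. We set $\xxi_j=\Lambda^{-1}\uu_{\T,j}$ for
$j\in J\cap J_\lambda$. Then
$\en{\xxi_j-\uu_{\T,j}}\lesssim E_\T(\xxi_j)\le\rho(h_\T)$, which also gives the
estimate for $b(\xxi_i,\xxi_j)$. The eigenvalue bound in~\eqref{eq:apriori}
follows from the identity
\[
\lambda_{\T,j}-\lambda=c(\xxi_j-\uu_{\T,j},\xxi_j-\uu_{\T,j})
-\lambda\|\xxi_j-\uu_{\T,j}\|_b^2.
\]
Finally, the left hand side of~\eqref{eq:compare} is at most
$I_\T(\g,P_\T\xxi_j-\Lambda\xxi_j)$, where
\[
\g=(\xxi_j-P_\T\xxi_j)+\lambda(\xxi_j-\uu_{\T,j})
+(\lambda-\lambda_{\T,j})\uu_{\T,j}.
\]
Since $\|\g\|_0\lesssim E_\T(\xxi_j)$, Proposition~\ref{pr:res}(i)
and~\eqref{eq:super} give~\eqref{eq:compare}.\qed

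\subsection{Proof of Property~\ref{p:conc}}

This is the central part of the analysis. We expand the error
$\ee=\uu-P_\T\uu$ in localized multilevel pieces and sort them by their distance
from $\R$ in position and scale. Galerkin orthogonality shows that the far
pieces have a small sum. The near pieces are smooth at the scale of the far
elements, so they contribute little to the indicator there.

If $\R=\emptyset$, the statement holds with $\R^t=\emptyset$
by~\eqref{eq:releff} and Lemma~\ref{le:local}. We assume $\R\ne\emptyset$.

\smallskip
\emph{Step 1: multilevel expansion.}
Let $\nu=(n,x_\nu)$ run over the pairs formed by a level $n\ge0$ and an interior
vertex $x_\nu$ of $\U_n$. Let $\chi_\nu\in L_n$ be the hat function of $x_\nu$
and $S_\nu$ the interior of its support. Proposition~\ref{pr:known}(ii), (iii),
and the $L^2$ stability of the nodal bases give $\varphi_\nu\in\RE$ and
$\zz_\nu\in\RE^3$ such that
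\begin{equation}
\ee=\sum_\nu(\varphi_\nu\nabla\chi_\nu+\zz_\nu\chi_\nu),\qquad
\sum_\nu m_\nu^2\lesssim\en{\ee}^2,
\label{eq:expansion}
\end{equation}
where $m_\nu^2=4^n(\varphi_\nu^2+|\zz_\nu|^2)\|\chi_\nu\|_0^2$. For a set $A$ of
indices, let $\ee_A=\nabla\varphi_A+\zz_A$ be the corresponding partial sum and
$\ee_{A,n}$ its part of level $n$. Let $M_n^2$ be the sum of all $m_\nu^2$ of
level $n$. By Proposition~\ref{pr:known}(iii),
\begin{equation}
\en{\ee_A}^2+\|\nabla\zz_A\|_0^2\lesssim\sum_{\nu\in A}m_\nu^2,\qquad
\en{\ee_{A,n}}\lesssim M_n.
\label{eq:synthesis}
\end{equation}
For any two sets $A$ and $B$ we have the strengthened Cauchy--Schwarz inequality
\begin{equation}
|a(\ee_{A,n},\ee_{B,n'})|\lesssim2^{-|n-n'|/2}M_nM_{n'}.
\label{eq:scs}
\end{equation}
Indeed, let $n\le n'$, $\vv=\ee_{A,n}$, and $\ee_{B,n'}=\nabla\varphi+\zz$ with
$\varphi\in L_{n'}$, $\zz\in L_{n'}^3$. Let $\Gamma$ be the union of the faces
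of $\U_n$. Integrating by parts in $c(\vv,\zz)$ and $b(\vv,\nabla\varphi)$ on the
elements of $\U_n$, and using inverse inequalities for $\vv$, we get
\[
|a(\vv,\nabla\varphi+\zz)|\lesssim\en{\vv}\big(2^n(\|\varphi\|_0+\|\zz\|_0)
+2^{n/2}(\|\varphi\|_{0,\Gamma}+\|\zz\|_{0,\Gamma})\big).
\]
The norms on $\Omega$ are bounded by $C2^{-n'}M_{n'}$, and those on $\Gamma$ by
$C2^{-n'/2}M_{n'}$. This proves~\eqref{eq:scs}.

\smallskip
\emph{Step 2: distance from $\R$.}
Let $x_K$ be the barycenter of $K$. For $y\in\RE^3$ and $s>0$ we define
\[
D(y,s)=\min_{K\in\R}\max\Big\{\frac{s}{h_K},\frac{h_K}{s},
\frac{|y-x_K|}{h_K}\Big\}\ge1.
\]
The triangle inequality gives
$D(y',s')\le\big(\max\{s/s',s'/s\}+|y-y'|/s\big)D(y,s)$. Hence
\begin{equation}
\frac{D(y',s')}{D(y,s)}\lesssim\frac{\max\{s,s'\}}{\min\{s,s'\}}
\qquad\text{if }|y-y'|\lesssim\max\{s,s'\}.
\label{eq:lip}
\end{equation}
Let $\tilde h$ be the continuous piecewise affine function on $\T$ whose value at
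a vertex is the largest $h_K$ among the adjacent elements. Shape regularity
gives $\tilde h\simeq h_K$ on $K$ and $|\nabla\tilde h|\lesssim1$. We put
\[
s_\nu=2^{-n}+\tilde h(x_\nu),\qquad D_\nu=D(x_\nu,s_\nu),\qquad
D_K=D(x_K,h_K)\quad(K\in\T).
\]
The set $S_\nu$ is star-shaped with respect to $x_\nu$ and has diameter
$\lesssim2^{-n}$. Therefore $s_\nu\simeq2^{-n}+\tilde h(x)$ for every
$x\in S_\nu$. Using this at a common point, we deduce from~\eqref{eq:lip} that
\begin{align}
\max\{D_\nu/D_K,D_K/D_\nu\}&\lesssim1+2^{-n}/h_K
&&\text{if }S_\nu\cap K\ne\emptyset,
\label{eq:geo1}\\
\max\{D_\nu/D_{\nu'},D_{\nu'}/D_\nu\}&\lesssim2^{|n-n'|}
&&\text{if }S_\nu\cap S_{\nu'}\ne\emptyset.
\label{eq:geo2}
\end{align}

We let $\R^t$ consist of the elements with $D_K\le t^{2t}$ and of those sharing a
face with one of them. This set does not depend on $\uu$. If $D_K\le\sigma$,
then there is $K_0\in\R$ such that $K$ has volume at least $(h_{K_0}/\sigma)^3$
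and lies in the ball of center $x_{K_0}$ and radius $C\sigma h_{K_0}$. Each
$K_0$ accounts for at most $C\sigma^6$ such elements. Hence
$\card\R^t\lesssim t^{12t}\card\R$.

\smallskip
\emph{Step 3: splitting of the error.}
The $t$ sets $\{\nu:t^{2i}<D_\nu\le t^{2i+2}\}$, $i=0,\dots,t-1$, are disjoint.
One of them carries at most the fraction $1/t$ of $\sum_\nu m_\nu^2$. For this
$i$ we set $\sigma=t^{2i+1}$ and
\[
A_1=\{\nu:D_\nu\le\sigma/t\},\quad
A_2=\{\nu:\sigma/t<D_\nu\le\sigma t\},\quad
A_3=\{\nu:D_\nu>\sigma t\}.
\]
We write $\ee_r=\nabla\varphi_r+\zz_r$ for $\ee_{A_r}$, so that
$\ee=\ee_1+\ee_2+\ee_3$. By~\eqref{eq:expansion} and~\eqref{eq:synthesis},
\begin{equation}
\en{\ee_2}\lesssim t^{-1/2}\en{\ee},\qquad
\en{\ee_r}+\|\nabla\zz_r\|_0\lesssim\en{\ee}\quad(r=1,3).
\label{eq:middle}
\end{equation}
By~\eqref{eq:geo2}, pieces from $A_1$ and $A_3$ can overlap only if
$2^{|n-n'|}\gtrsim t^2$. Summing~\eqref{eq:scs} over these pairs of levels gives
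\begin{equation}
|a(\ee_1,\ee_3)|\lesssim t^{-1}\sum_nM_n^2\lesssim t^{-1}\en{\ee}^2.
\label{eq:cross}
\end{equation}

Suppose now that $S_\nu\cap K\ne\emptyset$ and that either $\nu\in A_3$ and
$D_K\le\sigma$, or $\nu\in A_1$ and $D_K>\sigma$. The left hand side
of~\eqref{eq:geo1} then exceeds $t$. If $t_0$ is large enough, it follows that
\begin{equation}
2^nh_K\lesssim t^{-1}.
\label{eq:coarse}
\end{equation}
After enlarging $t_0$, this implies that $K$ and its face neighbors have
generation at least $3n$, so each of them lies in an element of $\U_n$. In
particular,
\begin{equation}
\text{$\varphi_3,\zz_3$ are affine on $K$ if $D_K\le\sigma$},\qquad
\text{$\varphi_1,\zz_1$ are affine on $K$ if $D_K>\sigma$}.
\label{eq:affine}
\end{equation}

\smallskip
\emph{Step 4: the far part is small.}
If $\varphi$ and $\zz$ are affine on $K$, the field
$\nabla\varphi+\zz(x_K)+\frac12(\curl\zz)\times(x-x_K)$ belongs to $\Ned$ and has
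the same curl as $\zz$. Hence
$\beta_\T(K;\nabla\varphi+\zz)\lesssim h_K\|\nabla\zz\|_{0,K}$. We also have
$\beta_\T(K;\ee)=\beta_\T(K;\uu)$. By~\eqref{eq:affine}, using
$\ee_3=\ee-\ee_1-\ee_2$ in the second case,
\[
\beta_\T(K;\ee_3)\lesssim
\begin{cases}
h_K\|\nabla\zz_3\|_{0,K}&\text{if }D_K\le\sigma,\\
\beta_\T(K;\uu)+h_K\|\nabla\zz_1\|_{0,K}+\|\ee_2\|_{\curl,K}
&\text{if }D_K>\sigma.
\end{cases}
\]
The elements of $\R$ have $D_K=1$ and fall under the first case.
Lemma~\ref{le:local} and~\eqref{eq:middle} yield
\[
E_\T(\ee_3)\lesssim\beta_\T(\T\setminus\R;\uu)+(h_\T+t^{-1/2})\en{\ee}.
\]
By Galerkin orthogonality,
$\en{\ee_3}^2=a(\ee,\ee_3-P_\T\ee_3)-a(\ee_1,\ee_3)-a(\ee_2,\ee_3)$. Together
with~\eqref{eq:middle} and~\eqref{eq:cross}, this gives
\begin{equation}
\en{\ee_3}^2\lesssim(h_\T+t^{-1/2})\en{\ee}^2
+\en{\ee}\,\beta_\T(\T\setminus\R;\uu).
\label{eq:far}
\end{equation}

\smallskip
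\emph{Step 5: the indicator outside $\R^t$.}
Let $K\in\T\setminus\R^t$. All elements $K'\subset\widetilde K$ have
$D_{K'}>\sigma$. By Step~3, $\ee_1$ is affine on each of them, and on
$\widetilde K$ it is the sum of the $\ee_{A_1,n}$ over a set $\mathcal{L}_K$ of
levels satisfying~\eqref{eq:coarse}. For $n\in\mathcal{L}_K$, let $r_{K,n}$ be
the quantity $I_\T(K;0,\ee_{A_1,n})$ with the weight $h_K$ replaced by $2^{-n}$.
Then $I_\T(K;0,\ee_{A_1,n})^2\lesssim2^nh_K\,r_{K,n}^2$, and the
Cauchy--Schwarz inequality gives
\[
I_\T(K;0,\ee_1)^2\lesssim\Big(\sum_{n\in\mathcal{L}_K}2^nh_K\Big)
\sum_{n\in\mathcal{L}_K}r_{K,n}^2
\lesssim t^{-1}\sum_{n\in\mathcal{L}_K}r_{K,n}^2.
\]
For fixed $n$, each $K$ with $n\in\mathcal{L}_K$ lies in an element of $\U_n$,
and the jump terms of $\ee_{A_1,n}$ vanish outside the faces of $\U_n$. By
Proposition~\ref{pr:res}(i) and~\eqref{eq:synthesis},
\[
\sum_{K:\,n\in\mathcal{L}_K}r_{K,n}^2\lesssim I_{\U_n}(0,\ee_{A_1,n})^2
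\lesssim M_n^2.
\]
Therefore
\begin{equation}
I_\T(\T\setminus\R^t;0,\ee_1)^2\lesssim t^{-1}\en{\ee}^2.
\label{eq:near}
\end{equation}
Finally, the triangle inequality and Proposition~\ref{pr:res}(iv) give
\[
\begin{split}
\zeta_\T(K;\uu)&\le I_\T(K;\lambda P_\T\uu,P_\T\uu+\ee_1)
+I_\T(K;(\lambda+1)\ee,0)+I_\T(K;0,\ee_1)\\
&\lesssim\|\ee_2+\ee_3\|_{\curl,\widetilde K}+h_K\|\ee\|_{0,\widetilde K}
+I_\T(K;0,\ee_1).
\end{split}
\]
We square, sum over $K\in\T\setminus\R^t$, and conclude by~\eqref{eq:middle},
\eqref{eq:far}, and~\eqref{eq:near}.\qed

\subsection{Proof of Theorems~\ref{th:main} and~\ref{th:split}}

We start with the part common to both theorems. Let $H>0$ be small and let
$\ell_0$ be given by Property~\ref{p:mesh}. For $k\ge\ell_0$, let $\xxi_j$ be the
eigenfunctions given by Property~\ref{p:source} on $\T_k$.
By~\eqref{eq:compare}, \eqref{eq:releff}, \eqref{eq:equiv},
and~\eqref{eq:dorfler}, for $H$ small enough,
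\begin{equation}
\eta_k^2\simeq\sum_{j\in J}E_k(\xxi_j)^2,\qquad
\max_{j\in J}\zeta_k(\M_k;\xxi_j)\gtrsim\eta_k,
\label{eq:transfer}
\end{equation}
with constants independent of $H$. The next lemma replaces the comparison
argument of~\cite{stevenson07}, which is where the smallness of $\theta$ is
usually needed.

\begin{lemma}
\label{le:count}
There is $\kappa>0$ such that the following holds if $H$ is small enough. If
$k\ge\ell_0$, $\R\subset\T_k$, and $\beta_k(\T_k\setminus\R;\uu)\le\kappa\eta_k$
for all eigenfunctions $\uu\in W$ with $\|\uu\|_b=1$, then
$\card\M_k\lesssim\card\R$.
\end{lemma}

\begin{proof}
We apply Property~\ref{p:conc} to each $\xxi_j$. By~\eqref{eq:compare},
\eqref{eq:equiv}, and~\eqref{eq:transfer},
\[
\eta_k(\T_k\setminus\R^t)^2\le C\big(t^{-1/2}+\rho(H)+\kappa\big)\eta_k^2,
\]
with $C$ independent of $t$, $H$, and $\kappa$. We fix these three parameters so
that the right hand side is at most $(1-\theta)\eta_k^2$. Then $\R^t$
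satisfies~\eqref{eq:dorfler}, and minimality gives
$\card\M_k\le\card\R^t\lesssim\card\R$.
\end{proof}

From now on $H$ and $\ell_0$ are fixed. We write $\delta_k=\delta(W,\Sg_k)$. This
sequence is nonincreasing, and it is positive by Lemma~\ref{le:ucp}. The same
lemma and Proposition~\ref{pr:res}(iii) give $\eta_k>0$. Only finitely many
meshes can occur up to level $\ell_0$, and on each of them the normalized
discrete eigenfunctions form a compact set. Hence
\begin{equation}
\delta_k\simeq\delta(W,W_k)\simeq\eta_k\simeq1,\qquad\card\M_k\lesssim1
\qquad\text{for }k\le\ell_0.
\label{eq:early}
\end{equation}

For an eigenfunction $\uu\in W$ and $\gamma\in(0,1]$, consider the quasi-error
$G_k(\uu)=E_k(\uu)^2+\gamma\zeta_k(\uu)^2$ of~\cite{CKNS}. Since
$\en{P_{k+1}\uu-P_k\uu}^2=E_k(\uu)^2-E_{k+1}(\uu)^2$,
Proposition~\ref{pr:res}(i) and (ii) give
\[
\zeta_{k+1}(\uu)\le\big(\zeta_k(\uu)^2-c_0\zeta_k(\M_k;\uu)^2\big)^{1/2}
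+C_0\big(E_k(\uu)^2-E_{k+1}(\uu)^2\big)^{1/2}.
\]
We square and use Young's inequality with parameter $2C_0^2\gamma\le1$. In view
of~\eqref{eq:releff}, we obtain
\begin{equation}
G_{k+1}(\uu)\le(1+C_1\gamma^2)G_k(\uu)-c_0\gamma\,\zeta_k(\M_k;\uu)^2,
\label{eq:G}
\end{equation}
with $C_1$ independent of $\gamma$. On each eigenspace, $G_k$ and
$\zeta_k(\M_k;\cdot)^2$ are quadratic forms. We extend them to $W$ as direct sums
over the eigenspaces, so that~\eqref{eq:G} holds on all of $W$. Traces and
determinants refer to the scalar product $b$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Since $J$ is a cluster, for $k\ge\ell_0$ the $\xxi_j$ form an almost orthonormal
basis of $W$. By~\eqref{eq:apriori}, \eqref{eq:transfer}, and~\eqref{eq:early},
\begin{equation}
\delta_k\simeq\eta_k\simeq\delta(W,W_k),\qquad
\max_{j\in J}|\lambda_j-\lambda_{k,j}|\lesssim\delta_k^2\qquad\forall k\ge0.
\label{eq:all}
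\end{equation}
For $k\ge\ell_0$, \eqref{eq:transfer} shows that the trace of
$\zeta_k(\M_k;\cdot)^2$ is $\gtrsim\eta_k^2\simeq\delta_k^2\simeq\tr G_k$,
uniformly in $\gamma$. Taking traces in~\eqref{eq:G}, we get
$\tr G_{k+1}\le(1+C_1\gamma^2-c_1\gamma)\tr G_k$ with $c_1>0$. This is a
contraction for small $\gamma$. Together with~\eqref{eq:early}, it gives
\begin{equation}
\delta_{k+m}\lesssim q^m\delta_k\qquad\forall k,m\ge0
\label{eq:contr}
\end{equation}
with some $q<1$, and~\eqref{eq:linear} is proved.

We turn to~\eqref{eq:instance}. Let $\kappa'\in(0,1)$ and an integer $p\ge1$ be
parameters to be chosen. Suppose that $\T\in\TT$ and $\ell$ satisfy
\begin{equation}
\delta(W,\Sg_\T)\le\kappa'\delta_\ell.
\label{eq:better}
\end{equation}
Then $\T\ne\T_0$, so $N(\T)\ge1$. Let $\mathcal{B}$ be the set of the $N(\T)$
tetrahedra that are bisected in the construction of $\T$. For
$\ell_0\le k<\ell$ we set
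\[
\R_k=(\T_k\setminus\T_{k+p})\cap\mathcal{B}.
\]
An element $K\in\T_k\setminus\R_k$ either belongs to $\T_{k+p}$ or is contained
in an element of $\T$. In the first case $(P_{k+p}\uu)|_K\in\Ned$, and in the
second $(P_\T\uu)|_K\in\Ned$. For every normalized eigenfunction $\uu\in W$, we
deduce from~\eqref{eq:all}, \eqref{eq:contr}, and~\eqref{eq:better} that
\[
\beta_k(\T_k\setminus\R_k;\uu)\lesssim E_{k+p}(\uu)+E_\T(\uu)
\lesssim\delta_{k+p}+\kappa'\delta_\ell\lesssim(q^p+\kappa')\eta_k.
\]
We fix $p$ and $\kappa'$ so that Lemma~\ref{le:count} applies. Then
$\card\M_k\lesssim\card\R_k$.

A tetrahedron belongs to $\T_k\setminus\T_{k+p}$ for at most $p$ values of $k$,
namely the last $p$ levels at which it is present. Hence
$\sum_k\card\R_k\le p\card\mathcal{B}=pN(\T)$. By~\eqref{eq:closure}
and~\eqref{eq:early},
\[
N(\T_\ell)\lesssim\sum_{k<\ell}\card\M_k\lesssim1+pN(\T)\lesssim N(\T).
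\]
Thus~\eqref{eq:better} implies $N(\T_\ell)<C_2N(\T)$ with a constant $C_2$.
Consequently, every $\T$ with $N(\T)\le N(\T_\ell)/C_2$ satisfies
$\delta_\ell<\delta(W,\Sg_\T)/\kappa'$. In view of~\eqref{eq:all}, this
is~\eqref{eq:instance}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:split}]
The bounds for $\uu_{\ell,j}$ and $\lambda_{\ell,j}$ follow
from~\eqref{eq:apriori}, \eqref{eq:transfer}, and~\eqref{eq:early}. Moreover,
$\eta_\ell\lesssim\delta_\ell\le\rho(h_\ell)$, which tends to zero by
Property~\ref{p:mesh}.

Let $\ell>\ell_0$, $d=\dim W$, and
$\widetilde G_k=G_k+(\eta^*_\ell)^2\|\cdot\|_b^2$. For $\ell_0\le k<\ell$,
\eqref{eq:G} gives $\widetilde G_{k+1}\le(1+C_1\gamma^2)\widetilde G_k$ on $W$.
By~\eqref{eq:transfer}, there is $j\in J$ with
$\zeta_k(\M_k;\xxi_j)^2\gtrsim\eta_k^2\gtrsim\widetilde G_k(\xxi_j)$. On this
vector the factor improves to $1+C_1\gamma^2-c_2\gamma$, with $c_2>0$
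independent of $\gamma$. Considering the eigenvalues of $\widetilde G_{k+1}$
relative to $\widetilde G_k$, we obtain
\[
\det\widetilde G_{k+1}\le
(1+C_1\gamma^2)^{d-1}(1+C_1\gamma^2-c_2\gamma)\det\widetilde G_k.
\]
For small $\gamma$ the factor is some $q_1<1$. Hence
$(\eta^*_\ell)^{2d}\le\det\widetilde G_\ell\lesssim q_1^{\ell-\ell_0}$, which
gives the first estimate in~\eqref{eq:split}.

Suppose next that $\delta(W,\Sg_\T)\le\kappa'\eta^*_\ell$ with $\kappa'$ small.
Then $\T\ne\T_0$ by~\eqref{eq:early}. For $\ell_0\le k<\ell$,
Lemma~\ref{le:count} applies to $\R=\T_k\cap\mathcal{B}$, with $\mathcal{B}$ as
above, and gives $\card\M_k\lesssim N(\T)$. Thus
$N(\T_\ell)\lesssim\ell N(\T)$, and the second estimate in~\eqref{eq:split}
follows by contraposition.

If $|W|_{\mathcal{A}_s}<\infty$, then~\eqref{eq:split} bounds $\eta^*_\ell$ by a
multiple of $\min\{q^\ell,(N(\T_\ell)/\ell)^{-s}\}$. The last assertion follows
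by using the first bound when $q^\ell\le N(\T_\ell)^{-s}$ and the second
otherwise.
\end{proof}

\section{Conclusions}

The standard adaptive edge element scheme for a cluster of Maxwell eigenvalues
converges linearly and is instance optimal, from any initial mesh and with any
bulk parameter in $(0,1)$. The main step is the concentration of the indicator
near the elements that carry the local best approximation error.

The constants are not explicit, because the length of the preasymptotic phase is
bounded by a compactness argument. For index sets that split a multiple
eigenvalue, we have proved optimal rates only for the best iterate and up to a
logarithmic factor. We do not know whether these two restrictions are necessary.

\end{document}
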